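\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Aut}{\operatorname{\underline{Aut}}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\T}{\mathbb{T}}

\begin{document}

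\title{Chevalley's theorem and $G$-torsors over a scheme of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Broshi proved that a flat affine group scheme of finite type over a Dedekind scheme is the stabilizer of a line, and that its torsors are described by tensor functors. We determine the exact range of both statements in characteristic zero. Over an excellent $\Q$-scheme with an ample family of line bundles, each holds for all groups if and only if the scheme is regular of dimension at most two. The main case is that of a rational surface singularity, where the obstruction is the trace of a $2$-form from a finite cover. As an application, we determine when all classifying stacks over such a base are quotient stacks.
\end{abstract}

\maketitle

\section{Introduction}

We begin with our conventions. The base $X$ is a noetherian scheme with an ample family of line bundles. This means that the affine open sets $X_s$, for $s$ a global section of a line bundle, form a basis of the topology. Affine, quasi-projective and Dedekind schemes all qualify. As in \cite{Br}, a \emph{flat algebraic group} is a flat affine group scheme of finite type, and a \emph{representation} is a linear action on a vector bundle of finite rank. A \emph{tensorial construction} $t(V)$ is obtained from $V$ by finitely many direct sums, tensor products, duals, and exterior and symmetric powers. For a line subbundle $L\subset t(V)$, we write $\Aut(V,L)$ for its stabilizer in $GL(V)$.

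Let $G$ be a flat algebraic group over $X$ and let $Y$ be an $X$-scheme. A \emph{fibre functor over $Y$} assigns to each open $U\subset X$ an exact $\O(U)$-linear tensor functor from representations of $G_U$ to vector bundles on $Y_U$, compatibly with restriction. A $G_Y$-torsor $P$ gives the fibre functor $F_P:V\mapsto P\times^GV$. We consider three properties of $G$.
\begin{enumerate}
\item[(C)] There are a representation $V$, a tensorial construction $t(V)$ and a line subbundle $L\subset t(V)$ such that $G\xrightarrow{\sim}\Aut(V,L)$.
\item[(T)] For every $X$-scheme $Y$, the functor $P\mapsto F_P$ is an equivalence from $G_Y$-torsors to fibre functors over $Y$.
\item[(R)] Every coherent $\O_G$-comodule is a quotient of a representation.
\end{enumerate}

A flat algebraic group over a local ring is \emph{defective} if the kernel of each of its representations has a closed fibre of positive dimension. It is equivalent to ask that each kernel have some fibre of positive dimension, because fibre dimension is upper semicontinuous along the identity section. We say that $G$ is \emph{defective at $x\in X$} if it is defective over the strict henselization $\O_{X,x}^{sh}$. Our main results are as follows.

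\begin{thm}\label{main1}
Suppose that $X$ is an excellent $\Q$-scheme. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ is regular of dimension at most two.
\item Every flat algebraic group over $X$ satisfies \textup{(C)}.
\item Every flat algebraic group over $X$ satisfies \textup{(T)}.
\item Every flat algebraic group over $X$ satisfies \textup{(R)}.
\item Every smooth algebraic group over $X$ is, \'etale-locally on $X$, a closed subgroup of some $GL_n$.
\end{enumerate}
\end{thm}

\begin{thm}\label{main2}
Let $x\in X$ be a point whose local ring is an excellent $\Q$-algebra. If this ring is singular or has dimension at least three, then some smooth algebraic group over $X$ is defective at $x$.
\end{thm}

Both proofs are completed in \S\ref{conclusion}.

\begin{remark}
The quadric cone $R=\mathbb{C}[u^2,uw,w^2]$ shows the central idea. If $M,N$ are commuting matrices over $R$ with joint eigenvalues $(m_iu,n_iw)$, where $m_i,n_i\in\Z$, then
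\[
\tr(dM\wedge dN)=\Bigl(\sum m_in_i\Bigr)\,du\wedge dw .
\]
The left side vanishes at the origin of the $(u,w)$-plane, so $\sum m_in_i=0$. Such matrices arise from the Lie algebra of a degenerating torus. By adding components to the group over an open subset of the base, we force the weights $(m_i,n_i)$ to have a symmetry of order three. This gives $\sum m_in_i=-\frac12\sum m_i^2$, so all weights vanish. In \S\ref{rational} we find a substitute for $du\wedge dw$ on every rational surface singularity.
\end{remark}

For Dedekind $X$, Broshi \cite[Theorems 1.1 and 1.2]{Br} proved (C), and proved (T) for faithfully flat $Y$ and faithful functors. We allow all $Y$ in (T), and the implication (iii)$\Rightarrow$(i) uses this. The sufficiency of (i) is essentially known, in any characteristic. Gabber proved linearity over regular bases of dimension at most two \cite[VI$_{\mathrm B}$ 13.2]{SGA3}, and Thomason studied (R) over such bases \cite{Th}. In \S\ref{regular} we combine their method with results of Totaro, Gross, Tonini and Sch\"appi.

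Our contribution is the full converse. Gille \cite{Gi} and Zhao \cite{Zh} showed that for a reductive group, linearity, Tannakian reconstruction and (R) are governed by the isotriviality of the radical. This gives failures over a nodal curve, but none over a normal base and none that persist \'etale-locally. Milne \cite{Mi} recorded the linearity of general flat algebraic groups as open even over the dual numbers. Sections \ref{defective} and \ref{three} reduce the converse to rational surface singularities by explicit examples. Sections \ref{traces} and \ref{rational} treat that case and are the heart of the paper.

Several ingredients come from elsewhere. The relation between local Picard groups and singularities is due to Mumford, Storch, Lipman \cite{Li} and Boutot \cite{Bo}. The example in \S\ref{three} is modelled on Raynaud's quotient of $\Ga^2$ over a plane that is not a scheme \cite[X.14]{Ra}. Traces of forms in families of cycles go back to Barlet and Ang\'eniol \cite{An}. Invariant forms that are not K\"ahler forms on a singular quotient were studied by Fogarty and Jamet \cite{Ja}.

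We do not classify the bases having points of positive characteristic. Nor do we treat the variant of Theorem \ref{main1} in which all groups are required to have connected fibres.

\section{Application to classifying stacks}

We first record a consequence of the main theorems for the stack $BG$ of $G$-torsors.

\begin{thm}
Let $X$ be an excellent $\Q$-scheme. If $X$ is regular of dimension at most two, then for every flat algebraic group $G$ we have $BG\cong[Z/GL_n]$ with $Z$ quasi-affine. Otherwise there is a smooth algebraic group $G$ such that, for every fppf cover $X'\to X$, the stack $BG_{X'}$ is not of the form $[Z/GL_n]$ with $Z$ an algebraic space.
\end{thm}

\begin{proof}
The first assertion follows from (R) and the theorem of Totaro and Gross recalled in Lemma \ref{RtoC}. For the second, let $G$ be defective at $x$ and put $R=\O_{X,x}^{sh}$. A presentation $BG_{X'}\cong[Z/GL_n]$ gives a representation $V$ of $G_{X'}$ that is faithful on every fibre. By \cite[17.16.2 and 18.5.11]{EGA}, there is an $X$-map $\Spec R'\to X'$ with $R'$ a finite free local $R$-algebra. Regard $V_{R'}$ as a representation of $G_R$. Its closed fibre surjects onto a fibre of $V$ and is therefore faithful. This is a contradiction.
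\end{proof}

\section{Algebraic groups over regular schemes of small dimension}\label{regular}

There is no hypothesis on the characteristic in this section. Let $G$ be a flat algebraic group over $X$.

\begin{lemma}\label{resolution}
If $X$ is regular of dimension at most two, then $G$ satisfies \textup{(R)}.
\end{lemma}

\begin{proof}
The comodule $\O_G$ is the filtered union of its coherent subcomodules (see the proof of \cite[Lemma 3.1]{Br}). Such a subcomodule $W$ is torsion-free. It is therefore locally free on an open set $j:U\to X$ whose complement has codimension two, and $j_*j^*W=W^{**}$ is a vector bundle. Every flat quasicoherent sheaf $F$ satisfies $F=j_*j^*F$. Applying this to $\O_G$ and $W^{**}\otimes\O_G$, we see that $W^{**}$ is a subcomodule of $\O_G$. Thus $\O_G$ is a filtered union of representations $V_i$.

For a coherent comodule $M$, the counit gives an isomorphism of sheaves $(M\otimes\O_G)^G\to M$. Hence the equivariant evaluation map
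\[
(M\otimes V_i)^G\otimes V_i^*\to M
\]
is surjective for large $i$. The coherent sheaf $(M\otimes V_i)^G$ has trivial action and is a quotient of a vector bundle on $X$.
\end{proof}

\begin{lemma}\label{RtoC}
For any $X$, property \textup{(R)} implies property \textup{(C)}.
\end{lemma}

\begin{proof}
We use the theorem of Totaro and Gross \cite{To,Gr}: a noetherian algebraic stack with affine stabilizers, on which every coherent sheaf is a quotient of a vector bundle, is isomorphic to $[Z/GL_n]$ with $Z$ a quasi-affine scheme. For $BG$, this gives a representation $V$ of rank $n$ whose frame bundle $P=\operatorname{Isom}(\O_X^n,V)$ is a $G$-torsor over $Z$. In particular, $G\to GL(V)$ is a monomorphism.

As $Z$ is quasi-affine and of finite type over $X$, there are global functions $f_1,\dots,f_m$ defining an immersion $Z\to\A^m_X$. The algebra $\O_P$ is the filtered union of the $GL(V)$-stable subsheaves
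\[
\bigoplus_{j\le d}\Sym^j\bigl((V^*)^{\oplus n}\bigr)\otimes\bigl(\textstyle\bigwedge^nV\bigr)^{\otimes N}.
\]
So the $f_i$ are $G$-invariant sections of one of these, say $t'(V)$. If a point $g$ of $GL(V)$ fixes all the $f_i$, then for any local frame $p$ the points $p$ and $gp$ have the same image in $Z$. Hence $g$ lies in $G$. We take $t(V)=\bigwedge^0V\oplus t'(V)^{\oplus m}$ and let $L$ be spanned by $(1,f_1,\dots,f_m)$.
\end{proof}

\begin{thm}\label{positive}
If $X$ is regular of dimension at most two, then $G$ satisfies \textup{(C)}, \textup{(T)} and \textup{(R)}.
\end{thm}

\begin{proof}
Only (T) remains. We use Tannaka duality in the form due to Tonini and Sch\"appi \cite[\S\S1.2 and 3]{Sch}. Let $\mathcal{X}$ be a noetherian algebraic stack with affine diagonal over a ring $A$, on which every coherent sheaf is a quotient of a vector bundle. For an $A$-algebra $B$, the groupoid $\mathcal{X}(B)$ is then equivalent to that of $A$-linear tensor functors, from vector bundles on $\mathcal{X}$ to finite projective $B$-modules, that preserve right exact sequences.

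A right exact sequence of vector bundles breaks into short exact sequences of vector bundles, so the last condition is equivalent to exactness. By Lemma \ref{resolution}, the duality applies to $BG_U$ for each affine open $U\subset X$. A fibre functor over $Y$ thus determines a torsor over each $Y_U$. By full faithfulness these torsors are canonically compatible with restriction. Since torsors, vector bundles and their morphisms glue, (T) follows.
\end{proof}

\section{Defective groups}\label{defective}

We start by reducing Theorem \ref{main2} to a local problem.

\begin{lemma}\label{extend}
Let $s$ be a section of a line bundle $\mathcal{L}$ on a noetherian scheme $S$, with $S_s=\Spec C$ affine. A smooth algebraic group $G$ over $C$ with free Lie algebra extends to a smooth algebraic group over $S$.
\end{lemma}

\begin{proof}
Let $I\subset\O(G)$ be the augmentation ideal. The deformation to the normal cone $\Spec\O(G)[\tau,I\tau^{-1}]$ is a smooth algebraic group over $C[\tau]$, graded by powers of $\tau$. It is $G$ at $\tau=1$ and $\Lie G\cong\Ga^d$ at $\tau=0$. We glue it along $\tau=0$ to $\Ga^d$ over $\Z$. This gives a graded smooth algebraic group over
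\[
D=C[\tau]\times_C\Z=\Z\oplus\tau C[\tau].
\]
Indeed, flat $D$-modules are equivalent to pairs of flat modules over $C[\tau]$ and $\Z$ identified over $C$, and the algebra glued from two smooth algebras is smooth (\cite[Th\'eor\`eme 2.2]{Fe}, \cite[Tag 08KQ]{St}).

The graded group descends to a subring $D_0$ generated by finitely many elements $c_j\tau^{m_j}$ with $m_j>0$. The relations among these are generated by finitely many homogeneous ones of positive degree. For large $N$, each $c_js^{Nm_j}$ extends to a section of $\mathcal{L}^{Nm_j}$ on $S$. The relations hold up to $s$-power torsion, so they hold exactly after increasing $N$. We obtain a graded map $D_0\to\bigoplus_m\Gamma(S,\mathcal{L}^{Nm})$, and hence a map $S\to[\Spec D_0/\Gm]$. The pullback of our group along this map extends $G$.
\end{proof}

\begin{lemma}\label{globalize}
If there is a defective smooth algebraic group $G$ over $R=\O_{X,x}^{sh}$, then some smooth algebraic group over $X$ is defective at $x$.
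\end{lemma}

\begin{proof}
Spread $G$ out, with free Lie algebra, to a standard \'etale neighborhood of $x$. This neighborhood is a principal open subset of a scheme $U'$ that is finite and free over an affine open $U\ni x$. Extend the group to $U'$ by Lemma \ref{extend}, and let $G'$ be its Weil restriction to $U$, which is smooth and affine. The given section of $U'_R\to\Spec R$ is open and closed, so $G$ is a direct factor of $G'_R$. Hence $G'$ is defective at $x$. Now shrink $U$ to a set $X_s$ on which $\Lie G'$ is free, and apply Lemma \ref{extend} again.
\end{proof}

Most of our groups are obtained by adding components. Let $H$ be a smooth algebraic group over a ring $R$, and let $\Omega\subset\Spec R$ be open. Suppose that $H'=H_\Omega\sqcup Q$ is a smooth group scheme over $\Omega$, with $H_\Omega$ a subgroup and $Q$ an affine scheme. Put $G=H\sqcup Q$. Each fibre power of $G$ is covered by the corresponding powers of $H$ and $H'$. So the group laws glue, and $G$ is a smooth algebraic group over $R$. We need two instances.
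\begin{enumerate}
\item[(A)] $\Omega=\Spec R_f$ and $H'=H_\Omega\rtimes W$, with $W$ finite \'etale over $\Omega$.
\item[(B)] $H$ is commutative and $Q$ is an $H_\Omega$-torsor whose total space is affine. In additive notation the group law is the dihedral one: $h\cdot q=q+h$, $q\cdot h=q-h$ and $q\cdot q'=q-q'$.
\end{enumerate}

For a finite locally free algebra $B$, let $\T_B$ be its group of units, a smooth algebraic group with Lie algebra $B$. Let $\xi,\xi'$ be the standard basis of $\Lie\Gm^2$, and let $\gamma$ be the automorphism of $\Gm^2$ of order three with $\xi\mapsto\xi'\mapsto-\xi-\xi'$. Over a $\Q$-algebra, a $\gamma$-invariant symmetric bilinear form $q$ on a module containing $\Lie\Gm^2$ satisfies
\begin{equation}\label{hexagon}
q(\xi,\xi)=q(\xi',\xi')=-2q(\xi,\xi'),\qquad q(\xi,\eta)=q(\xi',\eta)=0\ \text{ if }\gamma\eta=\eta.
\end{equation}
Both statements follow from $\xi+\gamma\xi+\gamma^2\xi=0$. When $\Gm$ acts on $V$, we write $V_n$ for the summand of weight $n$.

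\begin{lemma}\label{nonnormal}
If a noetherian local $\Q$-algebra $R$ is not normal, then there is a defective smooth algebraic group over $R$.
\end{lemma}

\begin{proof}
Suppose first that $R$ contains $\epsilon\ne0$ with $\epsilon^2=0$. Give $\Gm\times\A^2$ the Heisenberg law
\[
(t,a,b)(t',a',b')=\bigl(tt'(1+\epsilon ab'),\,a+a',\,b+b'\bigr).
\]
The subgroup $\Gm$ is central, and its element $1+\epsilon$ is a commutator. In a representation $V$, each $V_n$ is a subrepresentation, of rank $r$ say. Its determinant gives $(1+\epsilon)^{nr}=1$, so $nr=0$. Thus $\Gm$ acts trivially.

Now let $R$ be reduced, with total ring of fractions $K$. Choose $t=a/b\in K\setminus R$ that is a root of a monic $h\in R[T]$ of degree at least two. After adding a suitable integer multiple of $bT-a$ to $h$, we have $h'(t)\in K^\times$. Put $B=R[T]/(h)$. For some nonzerodivisor $f$ we have $B_f=R_f\times B'$, and the first coordinate of $T$ is $t$. The group $H=\T_B\times\Gm$ becomes $\Gm\times\T_{B'}\times\Gm$ over $R_f$. Apply (A), with $W=\langle\gamma\rangle$ acting on the two factors $\Gm$.

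For a representation $V$ of the resulting group, let $q(\eta,\eta')=\tr(\eta\eta'|V)$. This is an $R$-valued form on $\Lie H=B\oplus R\xi'$, and it is $\gamma$-invariant over $R_f$. By \eqref{hexagon},
\[
q(T,\xi')=t\,q(\xi,\xi')=-\frac t2\sum_n n^2\operatorname{rank}V_n .
\]
As $t\notin R$, the sum is zero. So the last factor $\Gm$ acts trivially.
\end{proof}

\begin{lemma}\label{picard}
Let $R$ be a normal noetherian local ring of dimension at least two, with punctured spectrum $U$. If $\Pic U$ is not a torsion group, then there is a defective smooth algebraic group over $R$.
\end{lemma}

\begin{proof}
Let $(x,y)$ be an ideal of height two and put $\Omega=D(x)\cup D(y)$. By normality $\Pic U\to\Pic\Omega$ is injective, so there is a $\Gm$-torsor $Q_1$ on $\Omega$ of infinite order. The affine scheme $Q_2=\Spec R[a,b]/(ax+by-1)$ is a $\Ga$-torsor on $\Omega$. The product $Q=Q_1\times_\Omega Q_2$ is affine over $Q_2$, so (B) applies with $H=\Gm\times\Ga$.

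Let $V$ be a representation and $r=\operatorname{rank}V_n$. Points of $Q$ give isomorphisms $V_n\to V_{-n}$. Their determinant, in fixed bases, is a unit on $Q$. It has weight $-nr$ under $\Gm$. It is $\Ga$-invariant, since $\Ga$ has no nontrivial characters over a reduced ring. It thus descends to $Q_1$ and shows that $nr$ kills the class of $Q_1$. Hence $nr=0$, and $\Gm$ acts trivially.
\end{proof}

The next lemma is standard. Recall that a normal local ring of dimension two has a \emph{rational singularity} if $H^1(Y,\O_Y)=0$ for a resolution $Y$.

\begin{lemma}\label{torsion}
Let $(R,\m,k)$ be an excellent, normal, strictly henselian local $\Q$-algebra whose punctured spectrum $U$ has torsion Picard group. If $\dim R=2$, then $\widehat R$ has a rational singularity. If $\dim R=3$, then $R$ is Cohen--Macaulay.
\end{lemma}

\begin{proof}
Completion preserves normality, and it does not change $\Pic U$ because $R$ is henselian \cite{El}. So we may assume that $R$ is complete and contains $k$. Every commutative group of finite type and positive dimension over $k$ has a $k$-point of infinite order. This is clear for $\Ga$ and $\Gm$, and is \cite[Theorem 10.1]{FJ} for abelian varieties.

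Let $\dim R=2$, and let $Y$ be a resolution with exceptional divisor $E$. If $H^1(\O_Y)\ne0$, then $H^1(\O_{nE})\ne0$ for large $n$. So $\Pic^0(nE)$ has an element of infinite order. It lifts to a line bundle $\mathcal{L}$ on $Y$, by the vanishing of $H^2$ on curves and Grothendieck's existence theorem. Some positive power of $\mathcal{L}$ is trivial on $U$, and hence equals $\O(D)$ with $D$ exceptional and numerically trivial. The intersection form is negative definite, so $D=0$. This is a contradiction.

Let $\dim R=3$. By normality, $R$ has depth at least two and $H^2_\m(R)$ has finite length. Under these hypotheses Boutot \cite[II.7.8]{Bo} constructs a group scheme locally of finite type over $k$, with tangent space $H^2_\m(R)$ and group of $k$-points $\Pic U$. It is smooth because $k$ has characteristic zero. Its points are torsion, so its dimension is zero and $H^2_\m(R)=0$.
\end{proof}

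\section{Algebraic groups in dimension three}\label{three}

Let $k$ be a field of characteristic zero, let $A=k[[x,y]]$, and put
\[
\theta=(\theta_1,\theta_2)=(x/y^2,\;y/x^2).
\]
We write $w=(a,b)$ for a pair of variables, and $\bar\phi\in k[a,b]$ for the reduction of $\phi\in A[a,b]$.

\begin{lemma}\label{translate}
Let $\phi\in A[a,b]$ with $\bar\phi\ne0$. Suppose that $x^ry^s\phi(w+\epsilon\theta)\in A[a,b]$, where $r,s\in\Z$ and $\epsilon=\pm1$. Then $\deg\bar\phi\le r+s$.
\end{lemma}

\begin{proof}
Let $a^ib^j$ occur in $\bar\phi$. Give $x,y,a,b$ the bidegrees $(1,0)$, $(0,1)$, $(1,-2)$, $(-2,1)$. Translation by $\epsilon\theta$ preserves bidegree, so we may replace $\phi$ by its homogeneous component containing $a^ib^j$. Then
\[
\phi=\theta_1^i\theta_2^j\,\psi(a/\theta_1,\,b/\theta_2)\quad\text{with }\psi\in k[\alpha,\beta].
\]
A monomial $\alpha^{i+m}\beta^{j+n}$ of $\psi$ contributes $x^{2n-m}y^{2m-n}a^{i+m}b^{j+n}$ to $\phi$. Thus either $m=n=0$ or $m,n>0$. It follows that $\psi=\alpha^i\beta^j(c+\alpha\beta\psi_1)$, with $c\in k^\times$ and $\psi_1$ a polynomial.

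In particular $\psi(\epsilon,\beta)\ne0$, so $\psi(\alpha+\epsilon,\beta+\epsilon)$ contains a monomial $\beta^n$ with $n\ge0$. This monomial contributes $x^ry^s\theta_1^i\theta_2^{j-n}b^n$ to $x^ry^s\phi(w+\epsilon\theta)$. Its exponent of $y$ is nonnegative, which gives $s\ge2i-j$. By symmetry $r\ge2j-i$, and so $r+s\ge i+j$.
\end{proof}

\begin{thm}\label{dimthree}
Over a Cohen--Macaulay local $\Q$-algebra $R$ of dimension three there is a defective smooth algebraic group.
\end{thm}

\begin{proof}
We first work over $\Q[x,y,z]$. Let $Q$ be the $\Ga^2$-torsor on $D(xy)\cup D(z)$ with sections $q_1$ over $D(xy)$ and $q_2$ over $D(z)$ related by $q_1=q_2+\theta/z$. Write its points over $D(z)$ as $q_2+(f_1,f_2)/z$. At the point $q_1+w$ we have $(f_1,f_2)=\theta+zw$. Since $xy\theta_1\theta_2=1$, the functions $f_1$, $f_2$ and $(xyf_1f_2-1)/z$ are regular on all of $Q$. So $xy$ and $z$ generate the unit ideal of $\O(Q)$. Their nonvanishing loci are affine, and therefore $Q$ is affine. Let $G=\Ga^2\sqcup Q$ be given by (B).

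Map $x,y,z$ to a system of parameters of $R$, and let $k$ be a coefficient field of $\widehat R$. Then $\widehat R$ is finite and free over $S=A[[z]]$. A representation of $G_R$ gives, by completion and restriction of scalars, a representation $(V,\rho)$ of $G_S$. It suffices to show that $\Ga^2$ acts trivially on $V/(x,y,z)V$.

For an $A$-algebra $C$ put $V_C=V\otimes_SC[[z]]$. For $w\in C^2$, consider the lattices
\[
\Lambda(w)=\rho(w/z)V_C,\qquad\Lambda'(w)=\rho(w/z)\rho(q_2)V_C
\]
in $V_C[1/z]$. They lie between $z^mV_C$ and $z^{-m}V_C$, for some $m$ independent of $C$ and $w$. The quotients of $V_C[1/z]$ by $\Lambda(w)$ and by $z^{-m}V_C$ are free $C$-modules, so $z^{-m}V_C/\Lambda(w)$ is projective. The same holds for $\Lambda'(w)$. If $xy$ is invertible in $C$, then $\rho(q_1)$ preserves $V_C$, and hence
\[
\Lambda'(w+\theta)=\rho(w/z)\rho(q_1)V_C=\Lambda(w).
\]

Thus $\Lambda$ and $\Lambda'$ are morphisms from $\A^2_A$ to the same Grassmannian of $z^{-m}V/z^mV$. As $A[a,b]$ is factorial, their Pl\"ucker coordinates are unimodular vectors $P,P'$ over $A[a,b]$. We have $P'(w+\theta)=uP(w)$ for a unit $u$ of $A[1/xy]$. After rescaling $P$ by a unit of $A$, we may take $u=x^ry^s$. Lemma \ref{translate} now gives
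\[
0\le\deg\bar P\le r+s,\qquad0\le\deg\bar P'\le-(r+s).
\]
So $\bar P$ is constant. This means that $\Lambda(w)=\Lambda(0)$ for the universal point $w$ over $k[a,b]$. Write $\rho(w)=\sum\rho_{ij}a^ib^j$ modulo $(x,y)$. Then every $z^{-i-j}\rho_{ij}$ has entries in $k[[z]]$. Hence $\rho(w)\equiv1$ modulo $(x,y,z)$.
\end{proof}

\section{Traces of differential forms}\label{traces}

For a finite extension $L/K$ of fields of characteristic zero, the trace of a differential form on $L$ is the sum of its conjugates. It is a differential form on $K$.

\begin{thm}\label{trace}
Let $R$ be a normal noetherian local domain containing a field $k$ of characteristic zero, and let $K$ be its fraction field. Let $b_1,b_2\in\overline K$ be integral over $R$, and put $L=K(b_1,b_2)$. Suppose that $\Tr_{L/K}(db_1\wedge db_2)$ is not in the image of $\Omega^2_{R/k}\to\Omega^2_{K/k}$. Then there is a defective smooth algebraic group over $R$.
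\end{thm}

\begin{proof}
The minimal polynomial $h_i$ of $b_i$ has coefficients in $R$. Put
\[
B=R[T_1,T_2]/(h_1(T_1),h_2(T_2)),\qquad H=\T_B\times\T_B .
\]
For a suitable $f\ne0$ we have $B_f=C\times C'$, where both factors are finite \'etale over $R_f$ and $T_i\mapsto b_i$ identifies $C\otimes K$ with $L$. Apply (A) with
\[
W=\Res_{C/R_f}\langle\gamma\rangle\times\Z/2 .
\]
The first factor acts on $\T_C\times\T_C=\Res_{C/R_f}\Gm^2$. The second inverts the copy of $\T_{C'}$ in the first factor of $H$.

Let $V$ be a representation of the resulting group. Over $\overline K$ the group $H$ is a split torus. Its Lie algebra has a standard basis $\xi_\sigma,\xi'_\sigma$, indexed by the $R$-algebra maps $\sigma:B\to\overline K$. The trace form of $V$ is
\[
q(\eta,\eta')=\sum_\mu\mu(\eta)\mu(\eta'),
\]
where $\mu$ runs over the weights with multiplicity. This form is invariant under $W(\overline K)$, which contains one copy of $\langle\gamma\rangle$ for each $\sigma$ factoring through $L$.

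If $\sigma$ does not factor through $L$, then the involution negates $\xi_\sigma$ and fixes every $\xi'_\tau$, so $q(\xi_\sigma,\xi'_\tau)=0$. If $\sigma$ factors through $L$, then \eqref{hexagon} gives $q(\xi_\sigma,\xi'_\tau)=0$ for $\tau\ne\sigma$, and
\[
q(\xi_\sigma,\xi'_\sigma)=-c/2,\qquad c=\sum_\mu\mu(\xi_\sigma)^2\in\Z .
\]
The Galois group permutes these $\sigma$ transitively, so $c$ does not depend on $\sigma$.

Choose an $R$-basis of $V$. Let $M$ and $N$ be the matrices of the elements $(T_1,0)$ and $(0,T_2)$ of $\Lie H$. Over $\overline K$, write $M=gM_0g^{-1}$ and $N=gN_0g^{-1}$ with $M_0,N_0$ diagonal. Then
\[
\tr(M\,dN)=\tr(M_0\,dN_0)+\tr\bigl(M_0[g^{-1}dg,N_0]\bigr)=\tr(M_0\,dN_0),
\]
since $M_0$ and $N_0$ commute. The weights take integer values on the standard basis, so
\[
\tr(M\,dN)=\sum_{\sigma,\tau}q(\xi_\sigma,\xi'_\tau)\,\sigma(T_1)\,d\tau(T_2)=-\frac c2\Tr_{L/K}(b_1\,db_2).
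\]
Applying $d$, we obtain
\[
\sum_{i,j}dM_{ij}\wedge dN_{ji}=-\frac c2\Tr_{L/K}(db_1\wedge db_2).
\]
The left side comes from $\Omega^2_{R/k}$, so $c=0$. Thus the torus $\T_L\times1$ lies in the generic fibre of the kernel of $V$, and the group is defective.
\end{proof}

\section{Rational surface singularities}\label{rational}

Let $k$ be an algebraically closed field of characteristic zero. Until Theorem \ref{nonkahler}, $(R,\m)$ is a complete normal local $k$-algebra of dimension two with residue field $k$ and a rational singularity. We write $K$ for its fraction field and $e$ for its multiplicity, and we use continuous differentials. A \emph{model} is a normal scheme proper and birational over $\Spec R$. We need four classical facts.
\begin{enumerate}[(a)]
\item The divisor class group of $R$ is finite \cite[17.1]{Li}.
\item Every model $Y$ has $H^1(Y,\O_Y)=0$ \cite[1.2]{Li}. Hence each integral exceptional curve is isomorphic to $\PP^1$.
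\item A $2$-form that is regular on the punctured spectrum is regular along every exceptional curve \cite[Chapter I, \S3]{KKMS}.
\item If $e=2$, then $R\cong k[[u,w]]^\Gamma$ for a nontrivial finite subgroup $\Gamma\subset SL_2(k)$ \cite{Ar,Du}.
\end{enumerate}

Let $E$ be an exceptional curve of a model, and let $v=\kappa\ord_E$ with $\kappa>0$. For a $2$-form $\omega$, put $v(\omega)=\kappa(\ord_E\omega+1)$. Call nonzero elements $f,g\in\m$ \emph{independent along $E$} if $f^{\ord_Eg}/g^{\ord_Ef}$ restricts to a nonconstant function on $E$. The form $d\log f\wedge d\log g$ has at most a simple pole along $E$. Its residue is, up to sign, the logarithmic differential of that function. Therefore
\begin{equation}\label{jacobian}
v(df\wedge dg)\ge v(f)+v(g),\quad\text{with equality if $f,g$ are independent along $E$.}
\end{equation}
Let $m(v)$ be the minimum of $v(df\wedge dg)$ over $f,g\in\m$. Every form coming from $\Omega^2_{R/k}$ has value at least $m(v)$.

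\begin{lemma}\label{key}
If $e\ge3$, there are an exceptional curve $E$ and nonzero $r,s\in\m$, independent along $E$, such that $s$ divides a power of $r$ and $v(r)<m(v)$.
\end{lemma}

\begin{proof}
We assume the contrary and derive a contradiction in five steps.

\emph{Step 1: elements of small value.} Let $0\ne r\in\m$ with $v(r)<m(v)$. Suppose that the strict transform of $\dv r$ meets $E$ at a point $P$ lying on no other exceptional curve. We claim that it meets the exceptional locus only at $P$.

Since $R$ is complete, the strict transform of a prime divisor meets the exceptional locus in one point. If the claim fails, the strict transform of some component $D$ of $\dv r$ therefore misses $P$. By (a), there is an $s$ whose divisor is a positive multiple of $D$, and $s$ divides a power of $r$. Near $P$, the divisor of $r^{\ord_Es}/s^{\ord_Er}$ is effective and nonzero, and it does not contain $E$. So this function vanishes at $P$ without vanishing on $E$. Then $r,s$ are independent along $E$, contrary to our assumption.

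Suppose that $E$ is the only exceptional curve of the model. Write $Z(f)$ for the set where the strict transform of $\dv f$ meets $E$. Write $f\sim g$ if $v(f-cg)>v(f)$ for some $c\in k^\times$. For nonzero $f,g\in\m$ we have
\begin{gather}
v(f)<m(v)\ \Longrightarrow\ Z(f)\text{ is one point},\label{onepoint}\\
Z(f)=Z(g)\text{ is one point, and }v(f^m)=v(g^n)\ \Longrightarrow\ f^m\sim g^n.\label{constant}
\end{gather}
The second implication holds because, by (b), $f^m/g^n$ restricts to a unit on an affine line.

\emph{Step 2: a projection to the plane.} Let $x,y$ generate a reduction of $\m$. Put $A=k[[x,y]]$, with fraction field $F$. Then $R$ is free of rank $e$ over $A$, and $R=A\oplus R^0$, where $R^0\subset\m$ is the kernel of $\Tr=\Tr_{K/F}$.

For real $\lambda\ge1$, let $v_\lambda$ be the monomial valuation on $F$ with $v_\lambda(x)=1$ and $v_\lambda(y)=\lambda$. If $\lambda=b/a$ in lowest terms, let $Y_\lambda$ be the normalized blowup of $\Spec R$ in $(x^b,y^a)$. It is finite over the corresponding weighted blowup of $\Spec A$. Its exceptional curves correspond to the extensions of $v_\lambda$ to $K$, and $y^a/x^b$ maps their union finitely onto $\PP^1$. The strict transform of $\dv y$ meets this union in the whole fibre over $0$.

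Suppose that $\lambda$ is rational and that $v_\lambda$ has a unique extension $v$ to $K$. Extend $v$ to $\overline F$. Every $F$-embedding of $K$ then preserves $v$, so $v(\Tr f)\ge v(f)$. We claim that
\begin{equation}\label{bound}
v(z)<1+\lambda\qquad\text{for all }z\in R\setminus(x,y)R .
\end{equation}
Some $A$-linear map $R\to A$ sends $z$ to $1$. Write it as $f\mapsto\Tr(hf)$. Then $h$ lies in the inverse different, so $h\,dx\wedge dy$ is regular on the punctured spectrum. By (c) and \eqref{jacobian}, we have $v(h)+1+\lambda>0$. On the other hand $v(h)+v(z)\le v(\Tr(hz))=0$. This proves \eqref{bound}.

\emph{Step 3: the case $\lambda=1$.} Since $\m$ is integral over $(x,y)$, each extension $v$ of $v_1$ has $v(\m)\ge1$ and $m(v)\ge2$. For general $c\in k$, the strict transform of $\dv(y-cx)$ meets the exceptional locus of $Y_1$ in $\sum_E\deg(E/\PP^1)$ points, each lying on only one curve $E$. By Step 1 this number is one. So there is a unique extension $v$, the function $y/x$ is a coordinate on its curve $E$, and its value group is $\frac1e\Z$.

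Let $z\in R^0\setminus(x,y)R^0$. By \eqref{bound}, $v(z)=1+i/e$ with $0\le i<e$. By \eqref{onepoint} and \eqref{constant}, we have $z^e\sim\ell^{e+i}$ for a linear form $\ell$ in $x,y$. If $i=0$, then $v(z-c\ell)>1$ for some $c\ne0$. This is impossible because $\Tr(z-c\ell)=-ec\ell$. So $1\le i<e$.

Let $z'$ be another such element with the same $i$, and with linear form $\ell'$. Then $(\ell/\ell')^{e+i}$ is an $e$th power in $k(E)$. Since $e\nmid e+i$, the forms $\ell,\ell'$ are proportional, and $z\sim z'$.

Elements of $(x,y)R^0$ have value at least two. So $v$ filters the $(e-1)$-dimensional space $R^0/(x,y)R^0$, with graded pieces of dimension at most one in $e-1$ possible degrees. Hence $R^0$ has an $A$-basis $z_1,\dots,z_{e-1}$ with $z_i^e\sim\ell_i^{e+i}$ for linear forms $\ell_i$. We have
\[
\bigl(z_i\ell_1^{i-1}/z_1^i\bigr)^e\sim(\ell_i/\ell_1)^{e+i},
\]
so as before the $\ell_i$ are all proportional. After a linear change of $x,y$, we have $z_i^e\sim y^{e+i}$ for all $i$.

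\emph{Step 4: increasing $\lambda$.} Let $T^e+\sum_{j=1}^ec_{ij}T^{e-j}$ be the characteristic polynomial of $z_i$ over $A$, and put $d_{ij}=j(e+i)/e$. Fix $t\in\overline F$ with $t^e=y$. Suppose that, for some $\lambda$ and $i$, the extension of $v_\lambda$ is unique and $z_i^e\sim y^{e+i}$. Then every conjugate of $z_i$ is $\sim t^{e+i}$. So either $v_\lambda(c_{ij})>\lambda d_{ij}$, or $c_{ij}^e\sim y^{j(e+i)}$. In both cases each monomial $x^py^q$ of $c_{ij}$ satisfies
\begin{equation}\label{newton}
p+\lambda q\ge\lambda d_{ij},
\end{equation}
with strict inequality if $p>0$. Moreover $y^{e+i}$ occurs in $c_{ie}$.

By Step 3 this applies to $\lambda=1$ and all $i$. Let $\lambda_0$ be the minimum of $p/(d_{ij}-q)$, over all $i,j$ and all monomials $x^py^q$ of $c_{ij}$ with $q<d_{ij}$. Put $\lambda_0=\infty$ if there are none. Only finitely many denominators occur, so $\lambda_0>1$, and $\lambda_0$ is rational if it is finite.

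For real $\lambda$ with $1\le\lambda\le\lambda_0$, all the inequalities \eqref{newton} hold. By the Newton polygon, every extension $v$ of $v_\lambda$ then has
\[
v(z_i)=\lambda(1+i/e).
\]
If $\lambda$ is irrational, then $v(z_1)$ has order $e$ modulo $\Z+\Z\lambda$, so the extension is unique. Uniqueness means that the characteristic polynomial of each nonzero element of $K$ has a Newton polygon with one slope. This is a closed condition on $\lambda$, so the extension is unique throughout the interval.

For rational $\lambda$ in the interval, \eqref{bound} applied to $z_{e-1}$ gives $\lambda<e/(e-1)$. Thus $\lambda_0$ is finite. Writing $\lambda_0=b/a$ in lowest terms, we have $1<b/a<1+1/(e-1)$, and therefore
\begin{equation}\label{denominator}
a\ge e .
\end{equation}

\emph{Step 5: the case $\lambda=\lambda_0$.} From now on $v$ and $E$ belong to $\lambda_0$. Each $df\wedge dg$ is an $R$-linear combination of such forms built from two distinct elements among $x,y,z_1,\dots,z_{e-1}$. So $m(v)\ge1+\lambda_0$ by \eqref{jacobian}. By \eqref{bound} and \eqref{onepoint}, each of the sets $Z(y)$ and $Z(z_i)$ is one point.

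Let $I$ be the set of $i$ with $z_i^e\not\sim y^{e+i}$. At $\lambda_0$, equality holds in \eqref{newton} for a monomial with $p>0$, so $I$ is not empty. Let $i\in I$. Then $Z(z_i)\ne Z(y)$ by \eqref{constant}. Hence $z_i^{ae}/x^{b(e+i)}$ is a unit at $Z(y)$, which is the only point of $E$ over $y^a/x^b=0$. Its norm is a unit at the image point. This says that the initial form of $c_{ie}$ contains a pure power of $x$. The exponent is $b(e+i)/a$, so $a$ divides $e+i$. By \eqref{denominator}, $a=e+i$. In particular $I=\{i\}$.

Since $e\ge3$, at least one of $1$ and $e-1$ is not in $I$. So one of $z_1/y$ and $y^2/z_{e-1}$ has a constant multiple $\tau\in K$ with $v(\tau^e-y)>v(y)$. Denote initial forms in the graded domain of $v$ by bars. Then $\bar x,\bar\tau$ are algebraically independent, and the initial forms of elements of $F$ lie in $k(\bar x,\bar\tau^e)$. No cancellation of initial forms can therefore occur in a sum $\sum_{n<e}f_n\tau^n$ with $f_n\in F$. It follows that $1,\tau,\dots,\tau^{e-1}$ is a basis of $K/F$, and that $\bar z_i\in k(\bar x,\bar\tau)$.

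By \eqref{newton}, $\bar z_i$ is integral over $k[\bar x,\bar y]$. So it is a polynomial in $\bar x,\bar\tau$. Now $v(\tau)=b/(ae)$ and $v(z_i)=b/e$. A monomial $x^p\tau^q$ of value $b/e$ satisfies $pae=b(a-q)$, so $q$ is $0$ or $a$. Thus
\[
z_i=c\tau^a+c'x^{b/e}+\text{terms of higher value},
\]
where $c,c'\in k$, and $c'=0$ unless $e$ divides $b$. Every conjugate of $\tau$ is $\sim t$. Since $\Tr z_i=0$ and $\bar t,\bar x$ are algebraically independent, taking traces gives $c'=0$. But then $z_i^e\sim y^{e+i}$, which contradicts $i\in I$.
\end{proof}

\begin{thm}\label{nonkahler}
Let $R$ be an excellent, normal, strictly henselian local $\Q$-algebra of dimension two, with coefficient field $k$ and fraction field $K$. Suppose that $R$ is not regular and that $\widehat R$ has a rational singularity. Then there are $b_1,b_2\in\overline K$, integral over $R$, such that $\Tr_{K(b_1,b_2)/K}(db_1\wedge db_2)$ is not in the image of $\Omega^2_{R/k}$.
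\end{thm}

\begin{proof}
We use Artin approximation for excellent henselian local rings \cite{Po}: a solution in $\widehat R$ of finitely many polynomial equations over $R$ is congruent, modulo any given power of the maximal ideal, to a solution in $R$. In both cases below $db_1\wedge db_2$ is defined over $K$, so its trace is a nonzero multiple of it. It then suffices to show that this form does not come from a $2$-form on $\widehat R$.

Suppose that the multiplicity is at least three. Take $E$ and $r,s\in\widehat R$ from Lemma \ref{key}, and write $r^n=ss'$. The values of $r,s$ and their independence along $E$ are unchanged by perturbations of high order. So we may assume that $r,s,s'\in R$. Put $b_2=s^{1/n}$ and $b_1=r/b_2$. Both are integral over $R$, since $b_1^n=s'$. We have
\[
db_1\wedge db_2=\frac{dr\wedge ds}{ns}.
\]
By \eqref{jacobian}, this form has value $v(r)<m(v)$, as required.

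Suppose that the multiplicity is two. By (d), $\widehat R$ is the completion of $R_0=k[u,w]^\Gamma$ at the origin. Approximate $R_0\to\widehat R$ modulo $\m^2$ by a $k$-algebra map $R_0\to R$. The new map also induces an isomorphism of completions. Embed $k(u,w)$ in $\overline K$ over $R_0$, and take $b_1=u$ and $b_2=w$. The form $du\wedge dw$ is $\Gamma$-invariant, so it is defined over $K$. A nontrivial finite subgroup of $SL_2(k)$ fixes no nonzero linear form. Hence every $df\wedge dg$ with $f,g\in k[[u,w]]^\Gamma$ vanishes at the origin, whereas $du\wedge dw$ does not.
\end{proof}

\section{Proof of the main theorems}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{main2}]
If $x'$ is a generization of $x$, there is a map $\O_{X,x}^{sh}\to\O_{X,x'}^{sh}$ over $X$. So a group that is defective at $x'$ is defective at $x$. We may therefore assume that $\dim\O_{X,x}\le3$. By Lemma \ref{globalize}, it suffices to find a defective smooth algebraic group over the excellent ring $R=\O_{X,x}^{sh}$.

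If $R$ is not normal, we use Lemma \ref{nonnormal}. Otherwise $R$ is either singular of dimension two or has dimension three. By Lemma \ref{picard}, we may assume that its punctured spectrum has torsion Picard group. In dimension three, Lemma \ref{torsion} and Theorem \ref{dimthree} give the group. In dimension two, Lemma \ref{torsion} shows that the singularity is rational, and Theorems \ref{nonkahler} and \ref{trace} give the group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{positive}, (i) implies (ii), (iii) and (iv). By Lemma \ref{RtoC}, (iv) implies (ii). Since $\Aut(V,L)$ is closed in $GL(V)$, (ii) implies (v).

Suppose that (i) fails. By Theorem \ref{main2}, some smooth algebraic group $G$ is defective at a point $x$, so (v) fails. Let $Y$ be a geometric point over $x$. Consider the kernels in $G_Y$ of all representations defined on open neighborhoods of $x$. These closed subgroups have positive dimension, and their collection is stable under finite intersections. So there is a smallest one, and it contains a point $g\ne1$. Then $g$ is a nontrivial automorphism of the trivial torsor over $Y$ that induces the identity on its fibre functor. Hence (iii) fails as well.
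\end{proof}

\begin{thebibliography}{KKMS}

\bibitem[An]{An} B. Ang\'eniol, \emph{Familles de cycles alg\'ebriques: sch\'ema de Chow}, Lecture Notes in Math. 896, Springer, 1981.

\bibitem[Ar]{Ar} M. Artin, \emph{On isolated rational singularities of surfaces}, Amer. J. Math. 88 (1966), 129--136.

\bibitem[Bo]{Bo} J.-F. Boutot, \emph{Sch\'ema de Picard local}, Lecture Notes in Math. 632, Springer, 1978.

\bibitem[Br]{Br} M. Broshi, \emph{$G$-torsors over a Dedekind scheme}, arXiv:1001.4777.

\bibitem[Du]{Du} A. Durfee, \emph{Fifteen characterizations of rational double points and simple critical points}, Enseign. Math. 25 (1979), 131--163.

\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES 32 (1967).

\bibitem[El]{El} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 553--603.

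\bibitem[Fe]{Fe} D. Ferrand, \emph{Conducteur, descente et pincement}, Bull. Soc. Math. France 131 (2003), 553--585.

\bibitem[FJ]{FJ} G. Frey and M. Jarden, \emph{Approximation theory and the rank of abelian varieties over large algebraic fields}, Proc. London Math. Soc. 28 (1974), 112--128.

\bibitem[Gi]{Gi} P. Gille, \emph{When is a reductive group scheme linear?}, arXiv:2103.07305.

\bibitem[Gr]{Gr} P. Gross, \emph{Tensor generators on schemes and stacks}, Algebr. Geom. 4 (2017), 501--522.

\bibitem[Ja]{Ja} G. Jamet, \emph{Differential forms and smoothness of quotients by reductive groups}, Compositio Math. 133 (2002), 151--171.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Li]{Li} J. Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES 36 (1969), 195--279.

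\bibitem[Mi]{Mi} J. S. Milne, \emph{Algebraic groups as automorphism groups of algebras}, arXiv:2012.05708.

\bibitem[Po]{Po} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986), 85--115.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes}, Lecture Notes in Math. 119, Springer, 1970.

\bibitem[Sch]{Sch} D. Sch\"appi, \emph{Constructing colimits by gluing vector bundles}, arXiv:1505.04596.

\bibitem[SGA3]{SGA3} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes I}, revised edition, Soc. Math. France, 2011.

\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Th]{Th} R. W. Thomason, \emph{Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes}, Adv. Math. 65 (1987), 16--34.

\bibitem[To]{To} B. Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. 577 (2004), 1--22.

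\bibitem[Zh]{Zh} Y. Zhao, \emph{Tannakian reconstruction of reductive group schemes}, arXiv:2107.12472.

\end{thebibliography}

\end{document}
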